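\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EX}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\DD}{\mathcal D}
\newcommand{\bz}{\mathbf z}
\newcommand{\bs}{\boldsymbol\sigma}
\newcommand{\db}{\bar\partial}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Borel Summability of Critical Ising Correlations]{Resumming Conformal Field Theory to the Lattice:\\ Borel Summability of Critical Ising Correlations}
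\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The corrections to the scaling limit of a critical lattice model are expected to form a series in the mesh size, with coefficients computed in the limiting field theory. The series diverges, and it is not clear that it determines the lattice correlations. We prove that it does for the critical Ising model on every doubly periodic isoradial graph. For any even number of spins we give the series in closed form and show that it is Borel summable. For all small mesh sizes, its Borel sum is exactly the lattice correlation. The only assumption is that no two points are aligned with one of finitely many directions. Without it, the series still gives the correlation up to an exponentially small error.

For two spins, the series is expressed through the Br\'ezin--Gross--Witten tau function. This extends to all orders the three corrections found by Au-Yang and Perk on the square lattice.
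\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Scaling Limits and Corrections to Scaling}

Seen from far away, a critical planar lattice model should become a Conformal Field Theory (CFT) \cite{BPZ}. For the spin correlations of the Ising model this is a theorem, both on the square lattice \cite{Dub,CHI} and on isoradial graphs with bounded angles \cite{CIM}.

The renormalization group predicts more than the limit. According to Wegner \cite{Weg} and Symanzik \cite{Sym}, the model at mesh size $\delta>0$ is the CFT perturbed by irrelevant operators, and each lattice observable is a series of CFT fields. A lattice correlation thus has an expansion in powers of $\delta$ whose coefficients belong to the continuum theory.

For the Ising model, the operators that may occur were classified by Caselle, Hasenbusch, Pelissetto and Vicari \cite{CHPV}. Explicit coefficients are known mostly for two spins on the square lattice. Rows and diagonals were treated with Toeplitz determinants \cite{Wu,MW}. In a general direction, Au-Yang and Perk obtained the first three corrections with the help of quadratic difference equations \cite{AP1,AP2}.

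\subsection{Summability}

These expansions do not converge. On the diagonal, for instance, the correlation is a ratio of Barnes functions and the coefficients grow factorially. An asymptotic series cannot see terms of size $e^{-c/\delta}$. Modes with wavelength comparable to $\delta$ are a natural source of such terms, and they are absent from the scaling limit. Knowing the expansion to all orders therefore leaves the following question open.
\begin{itemize}
\item Can the correlations at a \emph{positive} mesh size be recovered \emph{exactly} from the series supplied by the field theory?
\end{itemize}
We answer it affirmatively for the spin correlations of the critical Ising model in the plane. As far as we know, an answer was available only in special configurations, such as the diagonal, where the correlation is a classical special function.

\subsection{Strategy}

The main difficulty is that Borel summation requires complex values of $\delta$, for which there is no lattice model.

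As in \cite{CHI,CIM}, we read the ratio of two neighbouring spin correlations from a discrete holomorphic spinor. We sum this spinor along deformable contours against discrete holomorphic test functions. Such sums are used with monomials in \cite{HKV}; we use the discrete exponentials of \cite{Mer,Ken} and contours that run to infinity. The result is a discrete Laplace transform, with the same Stokes matrices as the Laplace transform of a continuous spinor (see \cite{SMJ,BJL} for the continuous mechanism).

After this transform, the mesh size appears only in explicit exponential factors, and there it can be made complex. We smooth the Stokes jumps into a $\db$-equation, in the spirit of \cite{MM}, and solve it in sectors covering all values of $\arg\delta$. The solutions differ by exponentially small amounts, which forces factorial bounds on their common expansion. A positivity property of rhombic tilings then lets us continue the true lattice solution to a half-plane $\Re\delta^{-1}>T$.

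\subsection{Main Result and Applications}

\subsubsection{Main Result}
For a vertex $u$ of a rhombic tiling with unit edges and $k$ odd, let $p_k(u)$ be the sum of the $k$-th powers of the steps of a path from $0$ to $u$. Let $Q_k$ be the suitably normalized quantum KdV charges of the Ising CFT; the first one is $Q_1=L_{-1}$. Informally, we prove the following.

\begin{thm*}
On a doubly periodic isoradial graph scaled to mesh size $\delta$, replace each lattice spin $\sigma_u$ by the CFT field
\[
C_\sigma\,\delta^{1/8}\exp\Big(\sum_{k\ \mathrm{odd}}\Big[\delta^k p_k(u)Q_k+\delta^k\overline{p_k(u)}\,\bar Q_k-\frac k2\,\delta^{2k}Q_k\bar Q_k\Big]\Big)\sigma(0).
\]
If no two of the points are aligned with an exceptional direction, the resulting series for the spin correlation is Borel summable. For all small $\delta$, its Borel sum equals the lattice correlation.
\end{thm*}

The precise statement is Theorem~\ref{thm:main}. There are finitely many exceptional directions. On the square and triangular lattices they are the directions of the bonds. In these directions we prove factorial bounds and an exponentially small truncation error, but we do not claim summability.

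\subsubsection{Application: The Two-Point Function}
For two spins, Theorem~\ref{thm:bgw} identifies the series as
\begin{equation}\label{eq:intro}
\EX[\sigma_u\sigma_v]\simeq C_\sigma^2\exp\Big(-\sum_{k\ \mathrm{odd}}k\,\partial_{q_k}\partial_{\bar q_k}\Big)\,|\tau_{\mathrm{BGW}}(q)|^2,\qquad q_k=p_k(u)-p_k(v).
\end{equation}
Here $\tau_{\mathrm{BGW}}$ is the Br\'ezin--Gross--Witten tau function,
\begin{align*}
\log\tau_{\mathrm{BGW}}={}&-\frac{\log q_1}{8}-\frac{3q_3}{128q_1^3}-\frac{45q_5}{1024q_1^5}+\frac{63q_3^2}{1024q_1^6}\\
&-\frac{7875q_7}{32768q_1^7}+\frac{25875q_3q_5}{32768q_1^8}-\frac{2407q_3^3}{4096q_1^9}+\cdots.
\end{align*}
It generates the intersection numbers of Norbury's $\Theta$-class on the moduli spaces of curves \cite{Nor,CGG}. Off the exceptional directions, the lattice two-point function is therefore a Borel sum of a series built from these numbers.

On the square lattice the steps satisfy $\alpha^4=-1$, so $q_3=-\bar q_1$, $q_5=-q_1$ and $q_7=\bar q_1$. With $q_1=2re^{i\theta}$, formula \eqref{eq:intro} gives
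\begin{align*}
\log\frac{\EX[\sigma_u\sigma_v]}{C_\sigma^2(2r)^{-1/4}}={}&\frac{-1+3\cos4\theta}{2^{8}r^2}+\frac{5+36\cos4\theta+63\cos8\theta}{2^{13}r^4}\\
&+\frac{-524-324\cos4\theta+24732\cos8\theta+28884\cos12\theta}{3\cdot2^{19}r^6}+\cdots.
\end{align*}
These are the corrections of Au-Yang and Perk.

\subsection{Organization of the Paper}
Section~\ref{sec:tools} collects the analytic tools, and Section~\ref{sec:ising} introduces the lattice model and the field theory. Section~\ref{sec:main} combines them to prove the main theorem. The proofs of the auxiliary statements are given in Sections~\ref{sec:aproofs} and~\ref{sec:fproofs}.

Throughout, $n\ge2$ is even, and $c,C$ are positive constants that may change from line to line. The index $k$ of $p_k$, $q_k$, $I_k$ and $Q_k$ is positive and odd.

\section{Rhombic Tilings and Laplace Transforms}\label{sec:tools}

\subsection{Tilings and Discrete Exponentials}

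Let $\Lambda$ be an edge-to-edge tiling of $\C$ by rhombi of side $1$. We colour its vertices alternately black and white, with a black vertex at $0$. We assume that the coloured tiling is invariant under a lattice $L$ of translations of rank two.

Let $\A$ be the finite set of edge vectors, $\bar\A$ its complex conjugate, and $\A_+$ a set of representatives of $\A/\pm$. For a vertex $w$, let $h_\alpha(w)$ be the number of steps $\alpha$ minus the number of steps $-\alpha$ in any path from $0$ to $w$. The restriction of $h_\alpha$ to $L$ extends to a real linear form $\nu_\alpha$ on $\C$, and $h_\alpha-\nu_\alpha$ is periodic. Set
\[
p_k(w)=\sum_{\alpha\in\A_+}h_\alpha(w)\alpha^k,\qquad e_\lambda(w)=\prod_{\alpha\in\A_+}\Big(\frac{1-\lambda\alpha}{1+\lambda\alpha}\Big)^{h_\alpha(w)}.
\]
Then $p_1(w)=w$. Moreover $e_\lambda(w)=\pm\overline{e_{1/\bar\lambda}(w)}$, with the sign $+$ for black $w$ and $-$ for white $w$.

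Let $\ell(x)=\log\frac{1+x}{1-x}$. For $|\lambda|\le1$, $\lambda\notin\bar\A$ and $z\in\C$, put
\[
S_\lambda(z)=\sum_{\alpha\in\A_+}\nu_\alpha(z)\ell(\lambda\alpha),\qquad \varrho(\lambda)=\sum_{\alpha\in\A_+}|\ell(\lambda\alpha)|.
\]
For $z\in L$ we have $e_\lambda(z)=e^{-S_\lambda(z)}$.

\begin{defn}
A vector $z\neq0$, or its direction, is \emph{exceptional} if
\[
\sum_{\alpha\in\A:\ \Im(\lambda\alpha)>0}\nu_\alpha(z)=0\quad\text{for some }\lambda\notin\bar\A\text{ with }|\lambda|=1.
\]
\end{defn}

\begin{prop}\label{prop:dir}
For $0<|\lambda|\le1$, $\lambda\notin\bar\A$, the real linear map $S_\lambda:\C\to\C$ is invertible. The direction $\Theta(\lambda)=\arg S_\lambda^{-1}(1)$ has the following properties.
\begin{enumerate}
\item[(a)] $\Theta(\lambda)=-\arg\lambda+O(|\lambda|^2)$ near $0$, and $|\nabla\Theta|\le C|\lambda|^{-1}e^{\varrho(\lambda)}$.
\item[(b)] If $|\lambda|=1$, then $\Theta(\lambda)$ is exceptional. There are finitely many exceptional directions.
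\item[(c)] There is $\eta_0\in(0,1)$ such that, for $z=e^{i(\Theta(\lambda)+\varphi)}$ with $|\varphi|\le\eta_0$,
\[
\Re S_\lambda(z)\ge c\varrho(\lambda),\qquad \Im S_\lambda(z)=b(\lambda)\sin\varphi,\qquad c|\lambda|\le b(\lambda)\le C|\lambda|.
\]
\end{enumerate}
\end{prop}
\begin{proof}See Section~\ref{sec:dirproof}.\end{proof}

We extend $\Theta$ and $\varrho$ to $|\lambda|>1$ by invariance under $\lambda\mapsto1/\bar\lambda$.

\subsection{Spinors}

Let $\zeta=(\zeta_1,\dots,\zeta_n)$ be distinct points, and let $\Pi(z)=\prod_j(z-\zeta_j)$. Let $\W$ be the space of functions $g(z)\Pi(z)^{-m-1/2}$, with $g$ a polynomial and $m\ge0$, that are $O(1/z)$ at infinity. Let $\W_0$ be the subspace with $m=0$.

These functions live on the double cover of $\C$ branched over $\zeta$. Near $\zeta_j$ we identify this cover with the Riemann surface of $(z-\zeta_j)^{1/2}$, continuously in $\zeta$. We write
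\[
f(z)=\sum_m f_{j,m}(z-\zeta_j)^{m-1/2},\qquad \hat f_j(\xi)=\sum_m\gamma_mf_{j,m}\xi^{-m},\qquad\gamma_m=\frac{\Gamma(m+\frac12)}{\sqrt\pi}.
\]
The series $\hat f_j$ is formal. Note that $\gamma_m\gamma_{-m}=(-1)^m$, and that differentiating $f$ multiplies $\hat f_j$ by $\xi$. Finally, set $V=V(\zeta)=\{(f_{j,0})_j:f\in\W_0\}\subset\C^n$.

\begin{lem}\label{lem:spinors}
\begin{enumerate}
\item[(a)] $V$ is its own orthogonal for the bilinear form $\sum_ja_jb_j$, and $\C^n=V\oplus\bar V$.
\item[(b)] For $m\ge1$ and $a\in\C^n$, there is $f\in\W$ with $\hat f(\xi)=\xi^m(a+O(1/\xi))$.
\item[(c)] For $f,g\in\W$, the series $\sum_j\hat f_j(-\xi)\hat g_j(\xi)$ is a polynomial in $\xi$ without constant term.
\end{enumerate}
\end{lem}
\begin{proof}
For $m\ge0$, the coefficient of $\xi^{-m}$ in (c) is the sum of the residues of $fg^{(m)}=O(z^{-2})$, so it vanishes. In particular $V$ is isotropic, and it clearly has dimension $n/2$. An isotropic space contains no nonzero real vector, so $V\cap\bar V=0$. For (b), take $g\Pi^{-m-1/2}$, where $\deg g<n$ and $g$ has prescribed values at the $\zeta_j$.
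\end{proof}

\subsection{Stokes Matrices}

Fix distinct points $\bz=(z_1,\dots,z_n)$, and call the directions $\arg(z_l-z_j)$ \emph{critical}. Fix $0<\eta<\eta_0/100$ such that distinct critical directions are more than $100\eta$ apart. If no critical direction is exceptional, we also require that they be more than $100\eta$ away from all exceptional directions. A direction is \emph{regular} if its distance to the critical ones is at least $\eta$.

Let $\zeta$ be close to $\bz$. For regular $\theta\in\R$, let $\Gamma_j^\theta$ be the ray $\arg(z-\zeta_j)=\theta$ on the double cover. Let $\theta_0$ be critical. Let $\varpi$ be a closed one-form that changes sign between the sheets and decays exponentially in the directions within $2\eta$ of $\theta_0$. Then
\begin{equation}\label{eq:stokes}
\int_{\Gamma_j^{\theta_0+\eta}}\varpi=\sum_l\mathsf M^{\theta_0}_{jl}\int_{\Gamma_l^{\theta_0-\eta}}\varpi .
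\end{equation}
Here $\mathsf M^{\theta_0}_{jj}=1$, we have $\mathsf M^{\theta_0}_{jl}=\pm2$ if $\arg(z_l-z_j)=\theta_0$, and all other entries vanish. To see this, cut the sector between the two rays from $\zeta_j$ along the rays $\Gamma_l^{\theta_0-\eta}$ that start inside it, and apply Stokes' theorem. The signs are topological, so they depend neither on $\varpi$ nor on $\zeta$.

We spread these jumps over intervals. Take a smooth function $\chi$ supported in $(-\eta,\eta)$, with integral $1$, and set
\[
\Omega(\theta)=\sum_{\theta_0\ \mathrm{critical}}\chi(\theta-\theta_0)\log\mathsf M^{\theta_0}.
\]
This matrix is real and $2\pi$-periodic, and its diagonal is zero. The entry $\Omega_{jl}(\theta)$ vanishes unless $\arg(z_l-z_j)$ is within $\eta$ of $\theta$.

Let $\mathsf M(\theta',\theta)$ be the propagator of $\partial_\theta x=\Omega x$. If $|\theta'-\theta|<\pi-2\eta$, the $(j,l)$ entry of $\mathsf M(\theta',\theta)-I$ vanishes unless $j\ne l$ and $\arg(z_l-z_j)$ is within $\eta$ of the interval between $\theta$ and $\theta'$. Indeed, these directions span a pointed convex cone.

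For an invertible diagonal matrix $E$, a \emph{Stokes family with weight $E$} is a solution of $\partial_\theta x=E^{-1}\Omega(\theta)Ex$. By \eqref{eq:stokes}, the vector $E^{-1}(\int_{\Gamma_j^\theta}\varpi)_j$ extends from regular $\theta$ to such a family.

\begin{prop}\label{prop:param}
For $\xi\ne0$ and $|\theta+\arg\xi|\le\frac\pi2-3\eta$ there are $n\times n$ matrices
\[
\Phi(\xi,\theta)\quad\text{and}\quad P(\xi,\theta)=\Phi(\xi,\theta)\diag(I_{n/2},\xi^{-1}I_{n/2})A^{-1},
\]
holomorphic in $\xi$ and $\zeta$, with the following properties, uniformly in $\theta$ and $\zeta$.
\begin{enumerate}
\item[(a)] The first $n/2$ columns of the invertible matrix $A=A(\zeta)$ span $V$.
\item[(b)] The columns of $\Phi$ are Stokes families with weight $\diag(e^{-\xi\zeta_j})$. As $\xi\to\infty$, each has the asymptotic expansion $\hat f(\xi)$ for some $f\in\W$.
\item[(c)] $\det P=1$, and $P=I+O(1/\xi)$ for $|\xi|\ge1$.
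\item[(d)] $\Phi^{-1}$, $P$ and $P^{-1}$ are $O(|\xi|^{-2/3})$ for $|\xi|\le1$.
\end{enumerate}
\end{prop}
\begin{proof}See Section~\ref{sec:paramproof}.\end{proof}

\subsection{Borel Summation}\label{sec:borel}

A function $g$ has the \emph{Gevrey expansion} $\sum a_mt^{-m}$ on an unbounded set if, on that set and for all $M\ge 0$,
\[
\Big|g(t)-\sum_{m<M}a_mt^{-m}\Big|\le C^{M+1}M!\,|t|^{-M}.
\]
Two functions with the same Gevrey expansion differ by $O(e^{-c|t|})$. Conversely, adding $O(e^{-c|t|})$ preserves a Gevrey expansion.

The \emph{Borel transform} of the series is $\mathcal B(s)=\sum_{m\ge1}a_ms^{m-1}/(m-1)!$. The series is \emph{Borel summable} if $\mathcal B$ converges near $0$ and extends analytically, with at most exponential growth, to a half-strip around $[0,\infty)$. Its \emph{Borel sum} is $a_0+\int_0^\infty e^{-ts}\mathcal B(s)\,ds$, for large $\Re t$.

We use three classical facts.
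\begin{itemize}
\item (Nevanlinna; see \cite{Sok}.) A function is the Borel sum of a series if and only if it is holomorphic on some half-plane $\Re t>T$ and has that series as its Gevrey expansion there.
\item (Ramis--Sibuya; see \cite{Lod}.) Suppose that finitely many open sectors cover a punctured neighbourhood of $\infty$, each carrying a bounded holomorphic function, and that these functions differ by $O(e^{-c|t|})$ on the overlaps. Then they have a common Gevrey expansion on all proper subsectors.
\item (See \cite{MS,Lod}.) Borel sums, and holomorphic functions with Gevrey expansions in sectors, are stable under products and under composition with functions analytic near $a_0$.
\end{itemize}

\section{Ising Model and Ising Field Theory}\label{sec:ising}

\subsection{Ising Model}

The spins $\sigma_u=\pm1$ live on the black vertices. The two black corners of a rhombus interact with the coupling $J$ given by $\sinh2J=\tan\varphi$, where $2\varphi$ is the angle of the rhombus at these corners. This is the critical Ising model on the isoradial graph of $\Lambda$. We write $\EX$ for its infinite-volume expectation. By \cite[Theorem 1.1]{CIM},
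\begin{equation}\label{eq:cim}
\EX[\sigma_u\sigma_v]\sim C_\sigma^2|u-v|^{-1/4}\quad\text{as }|u-v|\to\infty,\qquad C_\sigma=2^{1/6}e^{\frac32\zeta'(-1)},
\end{equation}
where $\zeta'$ is the derivative of the Riemann zeta function.

The next proposition contains all that we need from the lattice fermion.

\begin{prop}\label{prop:lattice}
Let $w_1$ be a white vertex, and let $w_2,\dots,w_n$ be black vertices. Let $N$ be large, with $Nz_j\in L$ for all $j$. Put $W_j=w_j+Nz_j$ and $E=\diag(e_\lambda(W_j))$. There is a locally Lipschitz function $x:\C^*\setminus\bar\A\to\C^n$ such that:
\begin{enumerate}
\item[(a)] $\db x=(\db\Theta)\,E^{-1}\Omega(\Theta)E\,x$.
\item[(b)] $x=O(|\lambda|^{-1/4})$ at $0$, $x=O(|\lambda|^{1/4})$ at $\infty$, and $x$ is bounded near $\bar\A$.
\item[(c)] If $w_1+\alpha$ is adjacent to $w_1$, then $x_1(\lambda)^2\to-\EX[\sigma_{W_1+\alpha}\sigma_{W_2}\cdots\sigma_{W_n}]^2$ as $\lambda\to\bar\alpha$.
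\end{enumerate}
The constants in {\rm(b)} may depend on $N$.
\end{prop}
\begin{proof}See Section~\ref{sec:latproof}.\end{proof}

\subsection{The Spin Field and Its Descendants}

We use the free fermion description of the Ising CFT \cite{DMS}. The modes $\psi_{j,m}$ and $\bar\psi_{j,m}$, for $1\le j\le n$ and $m\in\Z$, satisfy
\[
\{\psi_{j,m},\psi_{j,-m}\}=\{\bar\psi_{j,m},\bar\psi_{j,-m}\}=1,
\]
and all other anticommutators vanish. Let $\mathcal F$ be the module generated by a vector $\bs$, which stands for the product of $n$ spin fields, with the relations
\[
\psi_{j,m}\bs=\bar\psi_{j,m}\bs=0\quad(m>0),\qquad\bar\psi_{j,0}\bs=i\psi_{j,0}\bs.
\]
For $f\in\W$, put $\psi[f]=\sum f_{j,m}\psi_{j,m}$ and $\bar\psi[f]=\sum\overline{f_{j,m}}\,\bar\psi_{j,m}$. These are the sums of the residues of $f$ times the fermion. The quantum KdV charges \cite{BLZ} at the $j$-th point are the commuting operators
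\[
I_{j,k}=\frac12\sum_{m\in\Z}\frac{\gamma_m}{\gamma_{m-k}}\psi_{j,-m}\psi_{j,m-k},\qquad Q_{j,k}=\frac{2^{1-k}}{k}I_{j,k}.
\]
The operators $\bar Q_{j,k}$ are defined in the same way from $\bar\psi$.

\begin{prop}\label{prop:cft}
There is a unique linear functional $\langle\cdot\rangle_\zeta$ on $\mathcal F$ that satisfies the Ward identities $\langle\psi[f]O\rangle_\zeta=\langle\bar\psi[f]O\rangle_\zeta=0$ for all $f\in\W$ and $O\in\mathcal F$, and
\[
\langle\bs\rangle_\zeta=\Big(2^{-n/2}\sum_{\mu\in\{\pm1\}^n,\ \sum\mu_j=0}\ \prod_{j<l}|\zeta_j-\zeta_l|^{\mu_j\mu_l/2}\Big)^{1/2}.
\]
It is real analytic in $\zeta$. Moreover $\langle Q_{j,1}O\rangle_\zeta=\partial_{\zeta_j}\langle O\rangle_\zeta$ and $\langle\bar Q_{j,1}O\rangle_\zeta=\partial_{\bar\zeta_j}\langle O\rangle_\zeta$.
\end{prop}
\begin{proof}See Section~\ref{sec:cftproof}.\end{proof}

We collect the correlations of descendants in the formal series
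\[
\tau(q)=\Big\langle\exp\Big(\sum_j\sum_{k\ge3}\big(q_{j,k}Q_{j,k}+\bar q_{j,k}\bar Q_{j,k}\big)\Big)\bs\Big\rangle_{(q_{1,1},\dots,q_{n,1})}.
\]
Differentiating in $q_{j,k}$ inserts $Q_{j,k}$, also when $k=1$. The Ward identities are covariant under dilations, so uniqueness gives
\begin{equation}\label{eq:homog}
\tau\big((a^kq_{j,k})\big)=a^{-n/8}\tau(q),\qquad a>0.
\end{equation}

\subsection{The Series}

\begin{defn}
For distinct $z_1,\dots,z_n\in L$ and black vertices $u=(u_1,\dots,u_n)$, let $\ZZ_u\in\C[[\delta]]$ be given by
\[
\ZZ_u(\delta)=\exp\Big(-\frac12\sum_{j,k}k\,\delta^{2k}\partial_{q_{j,k}}\partial_{\bar q_{j,k}}\Big)\tau(q)\ \Big|_{\,q_{j,k}=\delta^kp_k(u_j)+\delta^{k-1}p_k(z_j)}.
\]
\end{defn}
Each coefficient is a finite combination of CFT correlations at $\bz$. The first one is $\langle\bs\rangle_\bz$.

The function of Proposition~\ref{prop:lattice} has a formal counterpart. Let $w_1$ be white and $w_2,\dots,w_n$ black. With $t=1/\delta$, put
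\begin{equation}\label{eq:D}
\begin{gathered}
\zeta_j=z_j+w_j/t,\qquad D=\diag(-1,1,\dots,1),\\
\DD_j(\lambda)=\exp\Big(-2\sum_{k\ge3}\big(p_k(w_j)+tp_k(z_j)\big)\frac{\lambda^k}k\Big).
\end{gathered}
\end{equation}
The \emph{reflection} of a vector function is $x^*(\lambda)=D\,\overline{x(1/\bar\lambda)}$.

\begin{prop}\label{prop:formal}
There is a $\C^n$-valued series $X(\lambda)=\sum_{m\ge0}\delta^mX^{(m)}(\lambda)$, where $X^{(m)}$ is a combination of $\lambda^{-m},\dots,\lambda^m$, such that:
\begin{enumerate}
\item[(a)] If $w_1+\alpha$ is adjacent to $w_1$, then $X_1(\bar\alpha)=\ZZ_{(w_1+\alpha,w_2,\dots,w_n)}(\delta)$.
\item[(b)] For every $f\in\W$ that is analytic in $\zeta$, both $x=X$ and $x=X^*$ satisfy
\begin{equation}\label{eq:ward}
\oint_{|\lambda|=t^{-1/2}}\sum_j\hat f_j(-2t\lambda)\,\DD_j(\lambda)\,x_j(\lambda)\,\frac{d\lambda}{\lambda}=0
\end{equation}
as an identity of formal Laurent series in $\delta^{1/2}$.
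\end{enumerate}
\end{prop}
\begin{proof}See Section~\ref{sec:formalproof}.\end{proof}

\section{Resummation at Positive Mesh Size}\label{sec:main}

\begin{thm}\label{thm:main}
Let $z_1,\dots,z_n\in L$ be distinct, and let $u_1,\dots,u_n$ be black vertices. Set
\[
G(N)=C_\sigma^{-n}N^{n/8}\,\EX[\sigma_{u_1+Nz_1}\cdots\sigma_{u_n+Nz_n}].
\]
\begin{enumerate}
\item[(a)] If no difference $z_l-z_j$ is exceptional, then $\ZZ_u(1/t)$ is Borel summable. For every sufficiently large integer $N$, its Borel sum at $t=N$ equals $G(N)$.
\item[(b)] In all cases, $G(N)$ has the Gevrey expansion $\ZZ_u(1/N)$. In particular, truncating the series at a suitable order proportional to $N$ leaves an error $O(e^{-cN})$.
\end{enumerate}
\end{thm}

We first prove the analogous statement for the ratio of two correlations that differ by one step of one spin.

\subsection{Complex Mesh Size}

Fix $w_1$ white and $w_2,\dots,w_n$ black. We use the notation \eqref{eq:D} for large complex $t$. Define $E=\diag(E_j)$ by
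\[
E_j(\lambda)=e_\lambda(w_j)\cdot\begin{cases}\exp(-tS_\lambda(z_j)),&|\lambda|<1,\\ \exp\big(-t\,\overline{S_{1/\bar\lambda}(z_j)}\big),&|\lambda|>1.\end{cases}
\]
For $t=N$ this is the weight of Proposition~\ref{prop:lattice}. For a locally Lipschitz function $\vartheta$ with values in $\R/2\pi\Z$, put
\[
B_\vartheta=(\db\vartheta)\,E^{-1}\Omega(\vartheta)E.
\]
Since $\Omega$ is real, the equation $\db x=B_\vartheta x$ is preserved by the reflection
\[
(x,\vartheta(\lambda),t)\mapsto(x^*,\vartheta(1/\bar\lambda),\bar t).
\]
We use it to carry definitions and estimates from $0$ to $\infty$.

Near $0$ we have $E=\DD E^0$, where $E^0=\diag(e^{-2t\lambda\zeta_j})$ and $\DD=\diag(\DD_j)=\exp O(|t\lambda^3|)$. We can therefore fix $\epsilon>0$ so small that, for $|\lambda|\le2\epsilon$, we have $|\Theta+\arg\lambda|\le\eta$ and
\begin{equation}\label{eq:decay}
\Big|\frac{E_l}{E_j}\Big|\le Ce^{-c|t\lambda|},\qquad\Big|\frac{E_l}{E_j}-\frac{E^0_l}{E^0_j}\Big|\le C|t\lambda^3|e^{-c|t\lambda|}
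\end{equation}
whenever $|\arg(t\lambda(z_l-z_j))|\le\frac\pi2-\eta$. Let $U=\{0<|\lambda|<2\epsilon\}\cup\{|\lambda|>1/(2\epsilon)\}$.

\begin{defn}
A \emph{system} consists of a function $\vartheta$ on $U$ and a matrix function $B$ on $\C^*$ that equals $B_\vartheta$ on $U$. It is \emph{admissible} on a set of values of $t$ if, uniformly on this set:
\begin{enumerate}
\item[(A1)] $|\nabla\vartheta|\le C/|\lambda|$ and $|\vartheta+\arg(t\lambda)|\le\frac\pi2-3\eta$ for $0<|\lambda|<2\epsilon$, and the same holds after reflection;
\item[(A2)] $B=O(e^{-c|t|})$ outside $U$.
\end{enumerate}
\end{defn}

Let $\kappa$ be a smooth cutoff that equals $1$ for $|\lambda|\le\epsilon$ and is supported in $|\lambda|<2\epsilon$. In the unit disc put
\[
\mathbf P=I+\kappa\,\big(P(2t\lambda,\vartheta(\lambda))-I\big).
\]
Outside the disc put $\mathbf P(\lambda)=D\,\overline{\tilde{\mathbf P}(1/\bar\lambda)}\,D$, where $\tilde{\mathbf P}$ is given by the previous formula for the reflected data. Write $V=V(\bz+w/t)$ and $V^*=\overline{V(\bz+w/\bar t)}$. All these objects are holomorphic in $t$, and $\C^n=V\oplus V^*$ uniformly for large $|t|$. Let $\mathbf e_1,\dots,\mathbf e_n$ be the standard basis.

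A \emph{solution} of the system is a continuous function $x$ on $\C^*$ with $\db x=Bx$, such that $y=\mathbf P^{-1}x$ is continuous on the Riemann sphere and
\begin{equation}\label{eq:bc}
y(0)\in V,\qquad y(\infty)-2\mathbf e_1\in V^*.
\end{equation}

\begin{lem}\label{lem:small}
For an admissible system and large $|t|$, the equation $\db x=Bx$ takes the form $\db y=Ky$, with $|K|\le C|t|^{-1}(1+|\lambda|^2)^{-1}$. There is a unique solution. It is holomorphic in $t$ on open sets where the system is admissible, and $y=O(1)$, $y_1=1+O(1/t)$.

If $\tilde y$ is continuous on the sphere, satisfies \eqref{eq:bc}, and $|\db\tilde y-K\tilde y|\le\gamma(1+|\lambda|^2)^{-1}$, then $|\tilde y-y|\le C\gamma$.
\end{lem}
\begin{proof}
Let $B^0$ be $B_\vartheta$ with $E^0$ in place of $E$. By Proposition~\ref{prop:param}(b), the function $P=P(2t\lambda,\vartheta(\lambda))$ satisfies $\db P=B^0P$. For $|\lambda|\le\epsilon$ we thus have $K=P^{-1}(B-B^0)P$. By (A1), \eqref{eq:decay} and Proposition~\ref{prop:param}(c,d),
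\[
|K|\le C\big(1+|t\lambda|^{-4/3}\big)|t\lambda^2|e^{-c|t\lambda|}\le C/|t|.
\]
For $\epsilon\le|\lambda|\le1$, the matrices $\mathbf P-I$, $\db\mathbf P$ and $B$ are all $O(1/t)$. Reflection gives the bound for $|\lambda|\ge1$.

The Cauchy transform $\mathcal Cg(\lambda)=\frac1\pi\int\frac{g(\mu)}{\lambda-\mu}d^2\mu$ inverts $\db$. It maps functions bounded by $(1+|\mu|^2)^{-1}$ to uniformly bounded continuous functions that vanish at $\infty$. So the equation is equivalent to $y=a+\mathcal C(Ky)$ with a constant $a$.

The conditions \eqref{eq:bc} give $a=a^0-\pi^*\mathcal C(Ky)(0)$. Here $\pi^*$ is the projection onto $V^*$ along $V$, and $a^0$ is the vector of $V$ with $a^0-2\mathbf e_1\in V^*$. We obtain a fixed point equation for $y$ whose linear part is $O(1/t)$ in the supremum norm. Since $a^0$ and $a^0-2\mathbf e_1$ are both isotropic, $a^0_1=1$. All the claims now follow from the Neumann series.
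\end{proof}

\begin{lem}\label{lem:compare}
If two systems are admissible at the same large $t$, their solutions differ by $O(e^{-c|t|})$ outside $U$.
\end{lem}
\begin{proof}
We mark the second system with primes. On $U$ put
\begin{equation}\label{eq:gauge}
\mathcal G=E^{-1}\mathsf M(\vartheta',\vartheta)E,
\end{equation}
using the lifts of $\vartheta$ and $\vartheta'$ given by (A1). Then $\db(\mathcal Gx)=B_{\vartheta'}\mathcal Gx$. By \eqref{eq:decay}, $\mathcal G-I=O(e^{-c|t\lambda|})$ for $|\lambda|<2\epsilon$.

Let $\tilde x=(I+\kappa(\mathcal G-I))x$ in the unit disc, and define $\tilde x$ outside it with the reflected cutoff. The error $\db\tilde x-B'\tilde x$ is $O(e^{-c|t|})$ and is supported in $\epsilon\le|\lambda|\le1/\epsilon$.

Near $0$ we have $P'=\mathcal G^0P$, where $\mathcal G^0$ is \eqref{eq:gauge} with $E^0$ in place of $E$. For fixed $t$ it follows that
\[
P'^{-1}\tilde x=y+P'^{-1}(\mathcal G-\mathcal G^0)Py=y+O(|\lambda|^{3-4/3}).
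\]
The same holds at $\infty$, so \eqref{eq:bc} is preserved. The last part of Lemma~\ref{lem:small} concludes the proof.
\end{proof}

\subsection{Ratios of Correlations}

Let $w_1+\alpha$ and $w_1+\alpha'$ be adjacent to $w_1$. With $W_j=w_j+Nz_j$, put
\[
R(N)=\frac{\EX[\sigma_{W_1+\alpha'}\sigma_{W_2}\cdots\sigma_{W_n}]}{\EX[\sigma_{W_1+\alpha}\sigma_{W_2}\cdots\sigma_{W_n}]}.
\]
Both correlations are positive, by Griffiths' inequality \cite{Gri} and \eqref{eq:cim}.

\begin{prop}\label{prop:ratio}
$R(N)$ has a Gevrey expansion. If no $z_l-z_j$ is exceptional, this expansion is Borel summable, and its Borel sum equals $R(N)$ for large $N$.
\end{prop}
\begin{proof}
To an admissible system we attach the number $x_1(\bar\alpha')/x_1(\bar\alpha)=1+O(1/t)$, where $x$ is its solution. We compare three kinds of systems.

\emph{Step 1: truncated systems.} For $\varphi\in\frac\pi4\Z$, take $\vartheta=-\arg\lambda-\varphi$ near $0$ and $\vartheta=-\arg\lambda+\varphi$ near $\infty$, and put $B=0$ outside $U$. This system is admissible for $|\arg t-\varphi|<\pi/4$. Call its ratio $R^\varphi(t)$. By Lemmas~\ref{lem:small} and~\ref{lem:compare} and the Ramis--Sibuya theorem, the functions $R^\varphi$ have a common Gevrey expansion $\hat R$.

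\emph{Step 2: the lattice system.} Take $\vartheta=\Theta$ and $B=B_\Theta$ everywhere, with $t>T$ real. The factors $e_\lambda(w_j)^{\pm1}$ are $O(e^{C\varrho})$. Hence Proposition~\ref{prop:dir}(a,c) gives $|B|\le Ce^{(C-ct)\varrho}$ outside $U$, where $\varrho\ge c$. For large $T$ the system is therefore admissible. Call its ratio $R^{\mathrm{lat}}(t)$.

Let $t=N$, let $x$ be the function of Proposition~\ref{prop:lattice}, and let $y=\mathbf P^{-1}x$. Near $0$,
\[
y=A\diag(I_{n/2},2t\lambda I_{n/2})\Phi^{-1}x,\qquad\Phi^{-1}x=O(|\lambda|^{-11/12}).
\]
So $y=O(|\lambda|^{-11/12})$, and $y$ tends to $0$ modulo $V$. Since $\lambda y\to0$, the equation $\db y=Ky$ holds across $0$. Since $y\in L^p_{\mathrm{loc}}$ for some $p>2$, it follows that $y$ is continuous at $0$, and $y(0)\in V$.

In the same way, $y$ is continuous at $\bar\A$ and at $\infty$, and
\[
y(\infty)-2y_1(\infty)\mathbf e_1=Dy(\infty)\in V^*.
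\]
By uniqueness, $x$ is $y_1(\infty)$ times the solution of the system. Proposition~\ref{prop:lattice}(c) now gives $R^{\mathrm{lat}}(N)=\pm R(N)$. The sign is $+$ because $R^{\mathrm{lat}}\to1$. By Lemma~\ref{lem:compare}, $R(N)=R^0(N)+O(e^{-cN})$, which proves the first claim.

\emph{Step 3: tilted systems.} Assume that no critical direction is exceptional. Take
\[
\vartheta_\pm=\Theta\mp4\eta\quad\text{for }|\lambda|<1,\qquad\vartheta_\pm=\Theta\pm4\eta\quad\text{for }|\lambda|>1,
\]
and $B=B_{\vartheta_\pm}$ off the unit circle. We claim that these systems are admissible for $\Re t>T$, $\pm\Im t>-1$.

Condition (A1) is immediate. For (A2), by symmetry it suffices to consider $\vartheta_+$ and $|\lambda|<1$. If $\Omega_{jl}(\vartheta_+)\ne0$, then $\arg(z_l-z_j)-\Theta\in[-5\eta,-3\eta]$. Proposition~\ref{prop:dir}(c) gives
\[
\Re\big(tS_\lambda(z_l-z_j)\big)\ge c\,\varrho(\lambda)\Re t+c\,|\lambda|\,|\Im t|-C,
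\]
and (A2) follows as in Step 2. Call the two ratios $R^\pm(t)$.

For real $t>T$, define $\mathcal G$ by \eqref{eq:gauge} everywhere off the unit circle, with $\vartheta=\Theta$ and $\vartheta'=\vartheta_\pm$. Near a point of the unit circle outside $\bar\A$, the direction $\Theta$ is close to an exceptional one. There $\Omega$ vanishes on $[\Theta-4\eta,\Theta+4\eta]$, so $\mathcal G=I$. At the points of $\bar\A$ we have $\mathcal G-I=O(e^{(C-ct)\varrho})\to0$.

Thus $\mathcal G$ is continuous on $\C^*$ and equals $I$ on $\bar\A$. As in Lemma~\ref{lem:compare}, but now without a cutoff, it maps the solution of the lattice system exactly to that of the tilted system. Hence $R^+=R^{\mathrm{lat}}=R^-$ on $(T,\infty)$.

The functions $R^\pm$ therefore glue to a holomorphic function on $\Re t>T$ that equals $R(N)$ at the integers. By Lemma~\ref{lem:compare}, it differs by $O(e^{-c|t|})$ from $R^\varphi(t)$, where $\varphi$ is nearest to $\arg t$. So it has the Gevrey expansion $\hat R$ on the whole half-plane, and Nevanlinna's theorem applies.
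\end{proof}

\subsection{Identification of the Expansion}

\begin{prop}\label{prop:ident}
We have $\hat R=X_1(\bar\alpha')/X_1(\bar\alpha)$, with $X$ as in Proposition~\ref{prop:formal}.
\end{prop}
\begin{proof}
Let $x$ be the solution of the truncated system with $\varphi=0$, for real $t$. We first show that $x$ satisfies \eqref{eq:ward} up to any power of $1/t$, provided that $\hat f$ is truncated at a high enough order.

For $0<|\lambda|<\epsilon$, both $\DD x$ and $P$ solve the equation with coefficient $B^0$. Hence $P^{-1}\DD x=y+P^{-1}(\DD-I)Py$ is holomorphic. It tends to $y(0)\in V$ at $0$. By Proposition~\ref{prop:param}(a), we can write $\DD x=\Phi r$ with $r$ holomorphic in $|\lambda|<\epsilon$. On $|\lambda|=t^{-1/2}$ we have $r=O(1)$.

On this circle $\xi=2t\lambda$ has modulus $2t^{1/2}$. By Proposition~\ref{prop:param}(b) and Lemma~\ref{lem:spinors}(c), the sum in \eqref{eq:ward} equals, up to a high power of $1/t$, a holomorphic function that vanishes at $0$. Its integral is thus as small as claimed. The same argument applies to $x^*$.

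On the annulus $t^{-3/4}\le|\lambda|\le t^{3/4}$, the function $x$ is bounded and $\db x$ is smaller than every power of $1/t$. Subtracting a Cauchy transform, we may take $x$ to be holomorphic there. Fix $M$, and truncate $X$ at a high order. The truncation is also bounded on the annulus. Put
\[
d=x-\beta X=\sum_{m\in\Z}d_m\lambda^m,
\]
where the bounded number $\beta$ is chosen so that the first entry of $d_0$ vanishes. Let $\|d\|$ be the maximum of $|d|$ on the two circles $|\lambda|=t^{\pm1/2}$.

Apply \eqref{eq:ward} to $d$ and $d^*$, with $f\in\W_0$ and with the functions $f$ of Lemma~\ref{lem:spinors}(b) for $m\le M$. On the contour, $\DD-I$ and $1/\xi$ are $O(t^{-1/2})$. We find that the quantities
\[
t^{|m|/2}|d_m|\quad(1\le|m|\le M),\qquad\operatorname{dist}(d_0,V),\qquad\operatorname{dist}(Dd_0,\bar V)
\]
are at most $C_M(t^{-1/2}\|d\|+t^{-M})$. Since $Dd_0=d_0$ and $V\cap\bar V=0$, the same bound holds for $|d_0|$. For $|m|>M$, Cauchy's estimate gives $|d_m|\le C_Mt^{-3|m|/4}$. Summing,
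\[
\|d\|\le C_M\big(t^{-1/2}\|d\|+t^{-M/4}\big).
\]
By the maximum principle, $d=O(t^{-M/4})$ on the unit circle. As $M$ is arbitrary, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\emph{Summing the ratios.} Move each offset from $u_j$ to $u_j+z_j$, one spin and one bond at a time. This writes $G(N+1)/G(N)$ as $(1+1/N)^{n/8}$ times a fixed finite product of ratios $R(N)$, up to a relabelling of the points. By Propositions~\ref{prop:ratio}, \ref{prop:ident} and~\ref{prop:formal}(a), the function $g(N)=\log G(N+1)-\log G(N)$ has the Gevrey expansion
\[
\log\frac{(1+1/t)^{n/8}\ZZ_{u+\bz}(1/t)}{\ZZ_u(1/t)}=\log\ZZ_u\Big(\frac1{t+1}\Big)-\log\ZZ_u\Big(\frac1t\Big).
\]
The equality follows from \eqref{eq:homog}. This series is $O(t^{-2})$, so its Borel transform $\mathcal B$ vanishes at $0$, and the limit $G(\infty)>0$ exists.

In case (a), $g(N)$ equals the Borel sum of its expansion. Summing over the integers from $N$ on, we get
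\[
\log\frac{G(N)}{G(\infty)}=-\int_0^\infty\frac{\mathcal B(s)}{1-e^{-s}}\,e^{-Ns}\,ds .
\]
The right-hand side is the Borel sum of $\log(\ZZ_u(1/t)/\ZZ_u(0))$. Indeed, a series without constant term is determined by its increment under $t\mapsto t+1$.

In case (b), $g(N)$ equals the Laplace integral of $\mathcal B$ over a short interval $[0,s_0]$, up to $O(e^{-cN})$. The last formula then holds with this truncation and this error. After exponentiating, both claims are reduced to the identity $G(\infty)=\langle\bs\rangle_\bz$.

\emph{The constant.} Steps 1 and 2 of Proposition~\ref{prop:ratio} for real $t$, and Proposition~\ref{prop:ident}, use only that $Nz_j\in L$, once $p_k$ is extended linearly from $L$ to $\C$. Their estimates are locally uniform in $\bz$, because the same $\eta$ and $\Omega$ serve for all nearby configurations.

Write a configuration $W$ of black vertices as $w+N\bz$, with $w$ bounded and $Nz_j\in L$. As long as $W/N$ stays in a compact set of configurations of distinct points, moving one spin across one bond changes
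\[
\log\big(\EX[\sigma_{W_1}\cdots\sigma_{W_n}]\big/\langle\bs\rangle_{W/N}\big)
\]
by $O(N^{-2})$. Any two such configurations are joined by $O(N)$ moves within a larger compact set. Hence $c_n=G(\infty)/\langle\bs\rangle_\bz$ depends neither on $\bz$ nor on $u$. By \eqref{eq:cim}, $c_2=1$.

By Griffiths' inequality, a correlation is at least the product of the two-point functions of any one pairing. By Newman's Gaussian inequality \cite{New}, it is at most the sum of these products over all pairings. Therefore
\[
\prod_{j=1}^{n/2}|z_{2j}-z_{2j-1}|^{-1/4}\le c_n\langle\bs\rangle_\bz\le\sum_{\text{pairings}}\ \prod_{\{j,l\}}|z_j-z_l|^{-1/4}.
\]
Keep the differences $z_{2j}-z_{2j-1}$ fixed and move the pairs far apart. Both $\langle\bs\rangle_\bz$ and the right-hand side tend to the left-hand side. So $c_n=1$. \qed

\subsection{The Two-Point Function}

Write $\partial_k=\partial/\partial q_k$. The Br\'ezin--Gross--Witten tau function is the unique formal series in $q_3,q_5,\dots$ with constant term $q_1^{-1/8}$ that satisfies the Virasoro constraints
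\begin{equation}\label{eq:vir}
\Big(\sum_k(k+2m)q_k\partial_{k+2m}+\frac12\sum_{a+b=2m}ab\,\partial_a\partial_b+\frac{\delta_{m,0}}8\Big)\tau_{\mathrm{BGW}}=0,\qquad m\ge0,
\end{equation}
where $a,b$ are positive and odd. See \cite{MMS,Ale}; the usual times are $t_k=\delta_{k,1}-q_k/k$.

\begin{thm}\label{thm:bgw}
For $n=2$ we have $\tau=|\tau_{\mathrm{BGW}}(q)|^2$, where $q_k=q_{1,k}-q_{2,k}$. Hence Theorem~\ref{thm:main} applies to the series \eqref{eq:intro}.
\end{thm}
\begin{proof}See Section~\ref{sec:bgwproof}.\end{proof}

\section{Complex Analysis Proofs}\label{sec:aproofs}

\subsection{Proof of Proposition \ref{prop:dir}}\label{sec:dirproof}

Extend each $h_\alpha$ affinely to the rhombi. The form $dh_\alpha\wedge dh_\beta$ has integral $\operatorname{sgn}\Im(\bar\alpha\beta)$ over a rhombus with sides $\pm\alpha,\pm\beta$, and it vanishes on all other rhombi. Integrating over $\C/L$ gives
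\[
\nu_\alpha\wedge\nu_\beta=\rho_{\alpha\beta}\operatorname{sgn}\Im(\bar\alpha\beta)\;d\Re z\wedge d\Im z,
\]
where $\rho_{\alpha\beta}$ is the number of such rhombi per unit area.

The odd function $\ell$ maps the disc conformally onto the strip $|\Im\ell|<\pi/2$. Its argument increases strictly along each circle $|x|=r\le1$, with total increase $2\pi$. So $\Im(\overline{\ell(\lambda\alpha)}\ell(\lambda\beta))$ has the sign of $\Im(\bar\alpha\beta)$, and
\[
\det S_\lambda=\sum_{\{\alpha,\beta\}\subset\A_+}\rho_{\alpha\beta}\,\big|\Im\big(\overline{\ell(\lambda\alpha)}\,\ell(\lambda\beta)\big)\big|\ge c|\lambda|\varrho(\lambda).
\]
Near $0$, the inequality follows from $\ell(x)\sim2x$. Near $\bar\alpha$, choose $\beta$ with $\rho_{\alpha\beta}>0$; then $\ell(\lambda\alpha)=\varrho(\lambda)+O(1)$, while $\ell(\lambda\beta)$ stays bounded and $|\Im\ell(\lambda\beta)|\to\pi/2$. Elsewhere the inequality holds by compactness.

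Write $S_\lambda(e^{i\Theta})=a>0$ and $S_\lambda(ie^{i\Theta})=b'+ib$, so that $\det S_\lambda=ab$. Clearly $a,|b'|\le C\varrho$ and $|b|\le C|\lambda|$. Hence $a\ge c\varrho$ and $b\ge c|\lambda|$, which gives (c).

The vector $e^{i\Theta}$ spans the kernel of the form $\Im S_\lambda$. This form has norm $b$, and its gradient in $\lambda$ is $O(1/\operatorname{dist}(\lambda,\bar\A))=O(e^{\varrho})$. Together with $S_\lambda(z)=2\lambda z+O(|\lambda^3z|)$, this gives (a).

For $|\lambda|=1$ we have $\Im S_\lambda=\frac\pi2\sum_{\Im(\lambda\alpha)>0}\nu_\alpha$. These forms are nonzero and finitely many, which gives (b). \qed

\subsection{Proof of Proposition \ref{prop:param}}\label{sec:paramproof}

For $f\in\W$ and regular $\theta$ with $|\theta+\arg\xi|\le\frac\pi2-\eta$, consider the vector with entries
\[
(\xi/\pi)^{1/2}\int_{\Gamma_j^\theta}f(z)e^{-\xi(z-\zeta_j)}\,dz .
\]
At $\zeta_j$ we take the finite part, that is, half the integral along a contour around the ray. The vector is $2\pi$-periodic in $\theta$, since the ray changes sheet while $\xi^{1/2}$ changes sign. By \eqref{eq:stokes} it extends to a Stokes family with weight $\diag(e^{-\xi\zeta_j})$.

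By Watson's lemma its expansion at infinity is $\hat f(\xi)$. Passing to non-regular $\theta$ adds only exponentially small terms. Since $f=O(1/z)$, the vector is $O(|\xi|^{1/2}\log(2/|\xi|))$ for $|\xi|\le1$.

Let the first $n/2$ columns of $\Phi$ come from a basis of $\W_0$. Let the others come from Lemma~\ref{lem:spinors}(b) with $m=1$, with vectors $a$ that complete a basis of $V$ to a basis of $\C^n$. Let $A$ be the matrix of leading coefficients. This gives (a), (b) and $P=I+O(1/\xi)$.

As $\Omega$ is traceless, $\det\Phi$ does not depend on $\theta$ and is holomorphic on $\C^*$. It is $O(|\xi|^{n/2}\log^n(2/|\xi|))$ at $0$ and is asymptotic to $\xi^{n/2}\det A$ at $\infty$. By Liouville's theorem it equals $\xi^{n/2}\det A$. So $\det P=1$, and Cramer's rule gives $\Phi^{-1}=O(|\xi|^{-1/2}\log^{n-1}(2/|\xi|))$. Part (d) follows. \qed

\subsection{Proof of Proposition \ref{prop:lattice}}\label{sec:latproof}

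\emph{The observable.} For an edge $\mathsf c$ with black end $u$ and white end $v$, put $\alpha_{\mathsf c}=v-u$. Let
\[
F(\mathsf c)=\alpha_{\mathsf c}^{-1/2}\,\EX[\sigma_u\mu_v\,\mu_{W_1}\sigma_{W_2}\cdots\sigma_{W_n}],
\]
where $\mu$ is the disorder operator of Kadanoff and Ceva. We use the following standard properties; see \cite{KC,Mer} and \cite[Section 2]{CIM}.
\begin{enumerate}
\item[(i)] $F$ is defined on the edges of the double cover branched over $W_1,\dots,W_n$, and it changes sign between the sheets.
\item[(ii)] On the four sides of each rhombus, $F(\mathsf c)$ is an affine function of $\bar\alpha_{\mathsf c}$. This is the propagation equation, whose solutions on a rhombus are spanned by $\alpha_{\mathsf c}^{\pm1/2}$.
\item[(iii)] If $v=W_1$, the expectation above equals $\pm\EX[\sigma_u\sigma_{W_2}\cdots\sigma_{W_n}]$.
\end{enumerate}
In the domain wall expansion the spins contribute only signs. So $|F(\mathsf c)|$ is at most the two-point function of the dual model between $v$ and $W_1$. The dual model is again critical and isoradial, and \eqref{eq:cim} gives $F(\mathsf c)=O(|v|^{-1/4})$.

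Along an edge oriented from $w$ to $w'$, the increment of $e_\lambda$ is
\[
de_\lambda=-\lambda(w'-w)\big(e_\lambda(w)+e_\lambda(w')\big).
\]
Around a rhombus, $\bar\alpha_{\mathsf c}(w'-w)$ alternates between $1$ and $-1$. Thus the sums of $de_\lambda$ and of $\bar\alpha_{\mathsf c}\,de_\lambda$ around the rhombus both vanish. By (ii), the discrete one-form $F\,de_\lambda$ is closed.

\emph{The transform.} For regular $\theta$ within $\eta_0/2$ of $\Theta(\lambda)$, put
\[
x_j(\lambda,\theta)=-\frac{\lambda^{-1/2}}{e_\lambda(W_j)}\sum_{\Gamma_j^\theta}F\,de_\lambda .
\]
The sum runs along an edge path that starts at $W_j$ and follows the ray of direction $\theta$ at bounded distance. The ray stays at distance at least $cN$ from the other branch points, so the choice of path is irrelevant. We regard $\Theta+\arg\lambda$ as a continuous real function that vanishes at $0$. Then the real number $\theta$ fixes the branch of $\lambda^{1/2}$, and $x$ is $2\pi$-periodic in $\theta$.

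By Proposition~\ref{prop:dir}(c), along the path we have
\[
|e_\lambda(w)/e_\lambda(W_j)|\le Ce^{\varrho(\lambda)(C-c|w-W_j|)}.
\]
So the sum converges and is locally holomorphic in $\lambda\in\C^*\setminus\bar\A$, also across the unit circle.

Relation \eqref{eq:stokes} holds for closed discrete forms by the same proof, with $\zeta=W/N$. Hence $x(\lambda,\cdot)$ extends to a Stokes family with weight $E$. The function $x(\lambda)=x(\lambda,\Theta(\lambda))$ satisfies (a) by the chain rule.

Near $0$ we have $|de_\lambda|\le C|\lambda e_\lambda|$, and so
\[
|x|\le C|\lambda|^{1/2}\sum_{m\ge1}m^{-1/4}e^{-cm|\lambda|}\le C|\lambda|^{-1/4}.
\]
Near $\infty$ we have $|de_\lambda|\le C|e_\lambda|$, and so $|x|\le C|\lambda|^{-1/2}\sum_{m\ge1}m^{-1/4}e^{-cm/|\lambda|}\le C|\lambda|^{1/4}$.

\emph{The points of $\bar\A$.} Let $\lambda$ be close to $\bar\alpha$. Proposition~\ref{prop:dir}(c) forces $\nu_\alpha(e^{i\theta})\ge c$. Along the path, therefore, $h_\alpha(w)-h_\alpha(W_j)\ge c|w-W_j|-C$.

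The affine extension of $h_\alpha$ is nondecreasing in the direction $\alpha$, with positive average slope. So for each integer $m$, the set $\{h_\alpha\ge m\}$ is a connected subcomplex of $\Lambda$. By changing a bounded initial piece of the path, we may assume that $h_\alpha\ge h_\alpha(W_j)$ on all of it. Since
\[
|e_\lambda(w)/e_\lambda(W_j)|\le C^{1+|w-W_j|}\,|\lambda-\bar\alpha|^{h_\alpha(w)-h_\alpha(W_j)},
\]
the sum is bounded near $\bar\alpha$. Passing to non-regular $\theta$ multiplies $x$ by $I+O(e^{(C-cN)\varrho})$, which tends to $I$. This completes (b).

For (c), start the path from $W_1$ with the edge $\mathsf c$ to $W_1+\alpha$, and continue inside $\{h_\alpha\ge h_\alpha(W_1)+1\}$. Only the first term survives as $\lambda\to\bar\alpha$, so $x_1^2\to\alpha F(\mathsf c)^2$. Since $\alpha_{\mathsf c}=-\alpha$, the claim follows from (iii). \qed

\section{Free Fermion Proofs}\label{sec:fproofs}

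We use the generating series $\phi_j(\xi)=\sum_m\gamma_m\psi_{j,-m}\xi^{-m}$, and likewise $\bar\phi_j$. Directly from the definitions,
\begin{equation}\label{eq:phi}
\psi[f]=[\xi^0]\sum_j\hat f_j(-\xi)\phi_j(\xi),\qquad[I_{j,k},\phi_j(\xi)]=\xi^k\phi_j(\xi).
\end{equation}

Let $\mathcal F_0$ be the subspace generated from $\bs$ by the zero modes. The boson--fermion correspondence of type B \cite{DJKM} states that $\mathcal F=\C[Q,\bar Q]\otimes\mathcal F_0$. It also states that, for a polynomial $\mathcal P$ and $v\in\mathcal F_0$,
\begin{equation}\label{eq:vertex}
\phi_j(\xi)\,\mathcal Pv=\exp\Big(\sum_k(2/\xi)^kQ_{j,k}\Big)\;\mathcal P\Big|_{Q_{j,k}\to Q_{j,k}-\frac2k(\xi/2)^k}\;\psi_{j,0}v .
\end{equation}
The same formula holds with bars.

\subsection{Proof of Proposition \ref{prop:cft}}\label{sec:cftproof}

Consider the space of linear combinations of modes that have finitely many terms with $m<0$. It contains two isotropic subspaces: the annihilator of $\bs$, and $\psi[\W]\oplus\bar\psi[\W]$.

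These subspaces are complementary. By Lemma~\ref{lem:spinors}(b), the coefficients $f_{j,m}$ with $m<0$ can be prescribed freely, so it suffices to check this on the zero modes. There the two subspaces are $\{(-ia,a):a\in\C^n\}$ and $V\times\bar V$. They are complementary because $V\cap\bar V=0$.

Thus $\mathcal F$ is freely generated from $\bs$ by the exterior algebra of $\psi[\W]\oplus\bar\psi[\W]$. The Ward identities therefore determine the functional up to a scalar. Each of its values is computed by finitely many steps of linear algebra, so it is real analytic in $\zeta$.

For $f$ holomorphic in $\zeta$, differentiating the local expansions gives
\[
\partial_{\zeta_j}\psi[f]=\psi[\partial_{\zeta_j}f]-[Q_{j,1},\psi[f]],\qquad\partial_{\zeta_j}\bar\psi[f]=0.
\]
Hence $O\mapsto\partial_{\zeta_j}\langle O\rangle-\langle Q_{j,1}O\rangle$ satisfies the Ward identities. It remains to check that it vanishes on $\bs$.

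Put $\mathsf f_{l,m}=\langle\psi_{l,-m}\psi_{j,0}\bs\rangle/\langle\bs\rangle$ and $a=(\mathsf f_{l,0})_l$. Then $\mathsf f_{l,m}=0$ for $m<0$, and $a_j=\frac12$. The Ward identities with $f\in\W_0$ give $a\in V$ and $a-\mathbf e_j\in\bar V$. So $a$ is the Hermitian projection of $\mathbf e_j$ onto $V$.

Let $g\Pi^{-1/2}\in\W_0$ have leading coefficients $a$. By the remaining Ward identities and Lemma~\ref{lem:spinors}, its coefficients are the $\mathsf f_{l,m}$. Put $\Sigma=\sum_{l\ne j}(\zeta_j-\zeta_l)^{-1}$. Since $Q_{j,1}\bs=\frac12\psi_{j,-1}\psi_{j,0}\bs$,
\[
\frac{\langle Q_{j,1}\bs\rangle}{\langle\bs\rangle}=\frac12\mathsf f_{j,1}=\frac{g'(\zeta_j)}{4g(\zeta_j)}-\frac\Sigma8 .
\]

On the other hand, let $\mathsf F$ be the matrix with entries $\zeta_l^m\Pi'(\zeta_l)^{-1/2}$, for $1\le l\le n$ and $0\le m<n/2$. By the Cauchy--Binet formula,
\[
\langle\bs\rangle^2=2^{-n/2}\det(\mathsf F^*\mathsf F)\prod_{l<l'}|\zeta_l-\zeta_{l'}|^{1/2}.
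\]
The projection $\mathsf F(\mathsf F^*\mathsf F)^{-1}\mathsf F^*$ onto $V$ has all diagonal entries equal to $\frac12$. Therefore
\[
\partial_{\zeta_j}\log\det(\mathsf F^*\mathsf F)=\operatorname{tr}\big(\partial_{\zeta_j}\mathsf F\,(\mathsf F^*\mathsf F)^{-1}\mathsf F^*\big)=\frac{g'(\zeta_j)}{2g(\zeta_j)}-\frac\Sigma2 .
\]
This gives $\partial_{\zeta_j}\log\langle\bs\rangle=g'(\zeta_j)/(4g(\zeta_j))-\Sigma/8$, as required. The antiholomorphic identity is proved in the same way. \qed

\subsection{Proof of Proposition \ref{prop:formal}}\label{sec:formalproof}

Let $q_{j,k}=\delta^kp_k(w_j)+\delta^{k-1}p_k(z_j)$, and put
\begin{align*}
\mathcal U&=\exp\Big(\sum_j\sum_{k\ge3}(q_{j,k}Q_{j,k}+\bar q_{j,k}\bar Q_{j,k})-\frac12\sum_{j,k}k\delta^{2k}Q_{j,k}\bar Q_{j,k}\Big),\\
X_j(\lambda)&=2\Big\langle\exp\Big(\sum_k\delta^k(\lambda^{-k}Q_{j,k}+\lambda^k\bar Q_{j,k})\Big)\,\mathcal U\,\psi_{j,0}\psi_{1,0}\bs\Big\rangle_\zeta .
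\end{align*}
This series has the required form. For $j=1$ and $\lambda=\bar\alpha$, the first exponential shifts $q_{1,k}$ by $\delta^k\alpha^k$, and $2\psi_{1,0}^2=1$. This proves (a).

We have $\bar\psi_{j,0}\psi_{1,0}\bs=iD_{jj}\psi_{j,0}\psi_{1,0}\bs$. So \eqref{eq:vertex} gives
\begin{align*}
2\langle\phi_j(2t\lambda)\,\mathcal U\psi_{1,0}\bs\rangle_\zeta&=\DD_j(\lambda)X_j(\lambda),\\
2\langle\bar\phi_j(2t/\lambda)\,\mathcal U\psi_{1,0}\bs\rangle_\zeta&=iD_{jj}\,\overline{\DD_j(1/\bar\lambda)}\,X_j(\lambda).
\end{align*}
By \eqref{eq:phi}, the two Ward identities for the vector $\mathcal U\psi_{1,0}\bs$ are the relations \eqref{eq:ward} for $X$ and $X^*$.

These relations hold at first as power series in $\delta$ at fixed $\xi=2t\lambda$. In $\DD_jX_j$, a positive power $\xi^m$ occurs only with powers of $\delta$ at least $2m/3$. We may therefore substitute $\xi=2\delta^{-1/2}e^{i\varphi}$, since each power of $\delta^{1/2}$ then receives finitely many terms. This proves (b). \qed

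\subsection{Proof of Theorem \ref{thm:bgw}}\label{sec:bgwproof}

For $m\ge0$, define operators on $\mathcal F$ by
\[
\mathcal I_k=\sum_jI_{j,k},\qquad\mathcal K_m=\sum_j\Big(\zeta_jI_{j,2m+1}+\sum_{a+b=2m}I_{j,a}I_{j,b}+\sum_kkI_{j,k+2m}\frac{\partial}{\partial I_{j,k}}\Big).
\]
Commuting $\mathcal K_m$ through the exponential and the shift in \eqref{eq:vertex} gives
\[
[\mathcal K_m,\phi_j(\xi)]=\xi^m(\zeta_j\xi-\xi\partial_\xi)\xi^m\phi_j(\xi).
\]
Under $f\mapsto\hat f_j$, the operator $z\partial_z+\frac12$ becomes $\zeta_j\xi-\xi\partial_\xi$. By \eqref{eq:phi},
\[
[\mathcal I_k,\psi[f]]=-\psi[\partial_z^kf],\qquad[\mathcal K_m,\psi[f]]=-\psi\big[\partial_z^m(z\partial_z+\tfrac12)\partial_z^mf\big].
\]
Both differential operators preserve $\W$, and $\mathcal I_k$ and $\mathcal K_m$ commute with $\bar\psi$. So for each of these operators $\mathcal K$, the functional $\langle\mathcal K\,\cdot\rangle$ satisfies the Ward identities. It is thus a scalar multiple of $\langle\cdot\rangle$.

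The scalar vanishes on commutators. We have $[\mathcal K_0,\mathcal I_k]=k\mathcal I_k$ and $[\mathcal K_0,\mathcal K_m]=2m\mathcal K_m$. Hence it is zero for all $\mathcal I_k$, and for $\mathcal K_m$ with $m\ge1$. For $\mathcal K_0$ and $n=2$, evaluation on $\bs$ gives $\sum_j\zeta_j\partial_{\zeta_j}\log\langle\bs\rangle=-\frac18$.

Apply these identities to the vector that defines $\tau$. There $I_{j,k}$ acts as $k2^{k-1}\partial_{q_{j,k}}$. The identities for $\mathcal I_k$ say that $\tau$ depends only on the differences $q_k=q_{1,k}-q_{2,k}$. The identity for $\mathcal K_m$, divided by $4^m$, is then \eqref{eq:vir}. The same holds in the conjugate variables.

These equations determine $\tau$ from its constant term $|q_1|^{-1/4}$. Indeed, give $q_k$ the weight $k-1$, and argue by induction on the weight of a monomial and then on its number of factors. The series $|\tau_{\mathrm{BGW}}|^2$ satisfies the same equations and has the same constant term, so it equals $\tau$.

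Finally, the two points contribute equally to the operator that defines $\ZZ_u$. Together with \eqref{eq:homog}, this gives \eqref{eq:intro}. \qed

\end{document}
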